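\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{hor}{H\"ormander's estimate}

\newcommand{\cn}{\mathbb{C}^n}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\wsq}{W^s_{(0,q)}(\Omega)}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rg}{range}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The Sobolev $\dbar$-Neumann problem]{A short solution of the
Sobolev $\dbar$-Neumann problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fontana, Krantz and Peloso solved the $\dbar$-Neumann problem for the
$W^s$ inner product by appealing to Kohn's global regularity theorem.
We derive their result directly from H\"ormander's $L^2$ estimate,
with no boundary regularity theory. The proof needs only a Lipschitz
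boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\cn$ be a bounded domain with smooth, or merely
Lipschitz, boundary, and let $s>0$. We write $H^s$ for the Sobolev
space on $\cn=\mathbb{R}^{2n}$, with
\[
\|F\|_{H^s}^2=\int(1+|\xi|)^{2s}|\widehat F(\xi)|^2\,d\xi ,
\]
and $W^s(\Omega)$ for the space of restrictions to $\Omega$, with the
quotient topology. The $(0,q)$ forms with coefficients in $W^s(\Omega)$
make up the space $\wsq$. On it we fix any inner product
$\langle\cdot,\cdot\rangle_s$ that defines the topology, and we call
its norm $\|\cdot\|_s$. For integer $s$, Stein's extension theorem
\cite[Chapter VI]{Stein} identifies $W^s(\Omega)$ with the space of
functions whose derivatives of order at most $s$ lie in $L^2(\Omega)$.
One admissible choice is therefore that of \cite{FKP}:
\[
\langle\phi,\psi\rangle_s=\sum_{|J|=q}\sum_{|\alpha|\le s}
\frac{|\alpha|!}{\alpha!}\int_\Omega D^\alpha\phi_J\,
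\overline{D^\alpha\psi_J}.
\]

As in \cite{FKP}, the operator $\dbar$ is first defined on forms smooth
on $\overline\Omega$ and is then closed in the $W^s$ topology. The
symbols $\dom\dbar$, $\ker\dbar$ and $\rg\dbar$ always refer to this
closure, whose Hilbert space adjoint is $\dbar^*$. Since $\dbar^2=0$ on
smooth forms, $\rg\dbar\subseteq\ker\dbar$. Given $f\in\wsq$, the
\emph{$(\dbar,s)$-Neumann problem} asks for
$u\in\dom\dbar\cap\dom\dbar^*$ such that
\begin{equation}\label{problem}
\begin{cases}
(\dbar\dbar^*+\dbar^*\dbar)u=f,\\
\dbar u\in\dom\dbar^*,\quad \dbar^*u\in\dom\dbar .
\end{cases}
\end{equation}

L.~Fontana, S.~G.~Krantz and M.~M.~Peloso \cite[Theorem 2.1]{FKP}
solved \eqref{problem} on smoothly bounded pseudoconvex domains. All
the analysis in their proof lies in the equality $\rg\dbar=\ker\dbar$,
which they quote from J.~J.~Kohn \cite{Kohn}. That equality comes from
boundary regularity for a weighted $\dbar$-Neumann problem. One
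commutes tangential derivatives through the problem while preserving
the boundary condition, recovers the normal derivatives from the
equation, and uses elliptic regularization to turn the resulting
a priori estimates into true ones; see \cite[Chapter 6]{CS}. More
recent discussions of the $W^s$ theory, such as that of
D.~Chakrabarti and P.~Harrington \cite{CH}, rely on the same theorem.
Harrington \cite{Har} lowered the smoothness required of the boundary.
The Lipschitz case, already for $s=1$, is listed as an open problem by
M.-C.~Shaw \cite{Shaw}.

Our proof has none of these steps. We split a closed form into dyadic
pieces by convolutions that sample it only inside $\Omega$, so that the
pieces are still closed. We solve for each piece in $L^2$, smooth, and
add. This gives local solutions in $W^s$, which we glue by a partition
of unity. If $\Omega$ is first dilated by a factor $R$, solving costs
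$R^{1/2}$ in a suitable weighted norm, while differentiating the
partition gains $R^{-1}$. A geometric series then removes the error.

Several of these ideas are borrowed. The dyadic reproducing formula
with kernels supported in a cone is due to V.~Rychkov \cite{Ry}.
Z.~Shi and L.~Yao \cite{SY} brought Rychkov's construction to the
$\dbar$ equation on strongly pseudoconvex domains, and there Yao
\cite{Yao} glues local integral operators up to a compact error.
Applying H\"ormander's estimate at a sequence of scales and summing
goes back to A.~Dufresnoy \cite{Du}, who used shrinking pseudoconvex
neighborhoods. Absorbing errors by a strong Gaussian weight is Kohn's
idea \cite{Kohn}. What appears to be new is the way they are combined.

In Section 2 we reduce \eqref{problem} to the equality
$\rg\dbar=\ker\dbar$, and in Section 3 we prove that equality. The only
existence theorem that we quote is the following one
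\cite[Theorem 2.2.1$'$]{Ho}. It assumes no regularity of the boundary
and gives no control of derivatives.

\begin{hor}
Let $U\subset\cn$ be a bounded pseudoconvex open set, $q\ge1$ and
$R>0$. If $g\in L^2_{(0,q)}(U)$ and $\dbar g=0$ on $U$, then there is
$v\in L^2_{(0,q-1)}(U)$ with $\dbar v=g$ on $U$ and
\[
\int_U|v|^2e^{-|z|^2/R}\le R\int_U|g|^2e^{-|z|^2/R}.
\]
\end{hor}

\noindent Here and below, an equation \emph{on} an open set is meant in
the sense of distributions.

\section{Existence of the Neumann operator $N_s$}

The result of \cite{FKP} is the case of smooth boundary and integer $s$
in the next statement.

\begin{thm}\label{main}
Let $\Omega\subset\cn$ be a bounded pseudoconvex domain with Lipschitz
boundary, let $s>0$, and let $1\le q\le n$. For every $f\in\wsq$,
problem \eqref{problem} has exactly one solution $u\in\wsq$. It
satisfies $\|u\|_s\le c\|f\|_s$, with $c$ independent of $f$.
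\end{thm}

\begin{proof}
Proposition \ref{exact}, proved independently below, says that
$\rg\dbar=\ker\dbar$ in every positive degree. The rest is a standard
Hilbert space argument; for formula \eqref{N} in the $L^2$ setting,
see \cite{BS}.

Let $\Pi_q$ be the orthogonal projection of $\wsq$ onto $\ker\dbar$.
The operator $\dbar$ maps the $(0,q-1)$ forms in
$\dom\dbar\cap(\ker\dbar)^\perp$ bijectively onto $\rg\Pi_q$, and the
inverse is bounded by the closed graph theorem. Let $K_q$ be $\Pi_q$
followed by this inverse, and let $K_{n+1}=0$. Then
\[
\dbar K_q=\Pi_q,\qquad
K_q\dbar\phi=(I-\Pi_{q-1})\phi\quad\text{for }\phi\in\dom\dbar .
\]
By the second identity, $K_q^*$ maps into $\dom\dbar^*$ and
$\dbar^*K_q^*=I-\Pi_{q-1}$. Also $K_q^*=\Pi_qK_q^*$ maps into
$\ker\dbar$, while $K_{q+1}$ maps into
$(\ker\dbar)^\perp=(\rg\dbar)^\perp=\ker\dbar^*$. Put
\begin{equation}\label{N}
u=N_sf:=K_q^*K_qf+K_{q+1}K_{q+1}^*f .
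\end{equation}
Then $\dbar^*u=K_qf\in\dom\dbar$ and
$\dbar u=K_{q+1}^*f\in\dom\dbar^*$, and
\[
(\dbar\dbar^*+\dbar^*\dbar)u=\Pi_qf+(I-\Pi_q)f=f .
\]
The estimate holds with $c=\|K_q\|^2+\|K_{q+1}\|^2$.

If $u$ solves \eqref{problem} with $f=0$, pairing with $u$ gives
$\dbar u=0$ and $\dbar^*u=0$. Thus $u$ belongs to $\rg\dbar$ and is
orthogonal to it, so $u=0$.
\end{proof}

\section{The range of $\dbar$ in $W^s$}

We now come to the analytic part of the theorem.

\begin{prop}\label{exact}
Let $\Omega$, $s$ and $q$ be as in Theorem \ref{main}. If $f\in\wsq$
and $\dbar f=0$ on $\Omega$, then $f\in\rg\dbar$.
\end{prop}

The proof uses one lemma on convolutions, for which we need some
notation. Let $\ball(\zeta,r)$ be the open ball with center $\zeta$ and
radius $r$. Fix an integer $m>s$, and a function
$\eta\in C_0^\infty((-1,1)^{2n})$ whose translates
$\eta_\nu=\eta(\cdot-\nu)$, $\nu\in\mathbb{Z}^{2n}$, add up to $1$. By
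a \emph{weight} we mean a positive function $w$ on $\cn$ such that
$|\log w(z)-\log w(z')|\le2|z-z'|$. For compactly supported functions
or forms we set
\[
\|v\|_w^2=\int|v|^2w,\qquad
\tn{F}^2=\sum_\nu w(\nu)\,\|\eta_\nu F\|_{H^s}^2 .
\]
The Leibniz rule (with interpolation, if $s$ is not an integer) gives
$\|\chi F\|_{H^s}\le C\|\chi\|_{C^m}\|F\|_{H^s}$. Hence, with the same
constant for every weight,
\begin{equation}\label{mult}
\tn{\chi F}\le C\|\chi\|_{C^m}\tn{F}.
\end{equation}
If $F$ is supported in a fixed compact set, only finitely many $\nu$
contribute to $\tn{F}$. For such $F$ and a fixed weight, the norms
$\tn{F}$ and $\|F\|_{H^s}$ are therefore equivalent.

\begin{lem}\label{dyadic}
Let $\Gamma\subseteq\cn$ be a nonempty open convex cone. There are
convolution operators $A_k,B_k$, $k\ge0$, with kernels in
$C_0^\infty(\Gamma\cap\ball(0,1))$, and a constant $C$, such that the
following statements hold for every weight $w$.
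\begin{enumerate}
\item[(a)] If $F\in H^s$ has compact support, then $F=\sum_kB_kA_kF$
in $H^s$, and
\[
\sum_k4^{ks}\|A_kF\|_w^2\le C\,\tn{F}^2 .
\]
\item[(b)] If the $v_k$ are supported in a common compact set and
$\sum_k4^{ks}\|v_k\|_w^2$ is finite, then $u=\sum_kB_kv_k$ converges in
$H^s$, and
\[
\tn{u}^2\le C\sum_k4^{ks}\|v_k\|_w^2 .
\]
\end{enumerate}
\end{lem}

\noindent The point is that $C$ does not depend on $w$. On forms, $A_k$
and $B_k$ act coefficient by coefficient, so they commute with $\dbar$.

\begin{proof}[Proof of Proposition \ref{exact}]
\emph{Step 1: dilation.}
Pullback by a dilation is an isomorphism of Sobolev spaces that
preserves smooth forms and commutes with $\dbar$. So we may assume that
$\Omega\subseteq\ball(0,1)$, and it is enough to prove the proposition
for $R\Omega$, for a single value of $R$.

For each $\zeta\in\overline\Omega$ there are a radius $r>0$ and a
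nonempty open convex cone $\Gamma$ such that
\[
z-y\in\Omega\quad\text{whenever}\quad
z\in\Omega\cap\ball(\zeta,2r),\quad y\in\Gamma\cap\ball(0,r).
\]
This is clear at an interior point. Near a boundary point, $\Omega$ is
given in suitable orthonormal coordinates by $x_{2n}<h(x')$, where $h$
has Lipschitz constant $L$, and we take $\Gamma=\{y_{2n}>L|y'|\}$.
Cover $\overline\Omega$ by finitely many such balls
$\ball(\zeta_j,r_j)$, with cones $\Gamma_j$. Choose
$\chi_j\in C_0^\infty(\ball(\zeta_j,r_j))$ with $\sum_j\chi_j=1$ on
$\Omega$, and let $A_{jk},B_{jk}$ be the operators that Lemma
\ref{dyadic} attaches to $\Gamma_j$. The constants $C$ below may depend
on these choices, but not on $R$.

For $R\ge\max_j(1+1/r_j)$, put $\psi_j(z)=\chi_j(z/R)$ and
\[
V_j=R\bigl(\Omega\cap\ball(\zeta_j,r_j)\bigr),\qquad
U_j=R\bigl(\Omega\cap\ball(\zeta_j,2r_j)\bigr).
\]
Each $U_j$ is pseudoconvex, being the intersection of $R\Omega$ with a
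ball. Moreover $R\Omega\cap\supp\psi_j\subseteq V_j$, and
\begin{gather}
V_j-y\subseteq U_j,\quad U_j-y\subseteq R\Omega
\qquad\text{for }y\in\Gamma_j\cap\ball(0,1),\label{cone}\\
\|\psi_j\|_{C^m}\le C,\qquad\|\dbar\psi_j\|_{C^m}\le C/R .\label{cut}
\end{gather}
We use the weight $w(z)=\exp\bigl(-\min(|z|,R)^2/R\bigr)$. Its
logarithm has Lipschitz constant $2$, and it equals $e^{-|z|^2/R}$ on
$R\Omega$.

\smallskip
\emph{Step 2: an approximate solution.}
Let $Z$ be the space of $(0,q)$ forms $F$ with coefficients in $H^s$
and support in $S=\bigcup_j\supp\psi_j$ such that $\dbar F=0$ on
$R\Omega$. Take $F\in Z$. By the second inclusion in \eqref{cone},
$\dbar A_{jk}F=0$ on $U_j$. H\"ormander's estimate gives forms
$v_{jk}$, which we extend by zero outside $U_j$, such that
\[
\dbar v_{jk}=A_{jk}F\ \text{ on }U_j,\qquad
\|v_{jk}\|_w^2\le R\,\|A_{jk}F\|_w^2 .
\]
By Lemma \ref{dyadic}, the series $u_j=\sum_kB_{jk}v_{jk}$ converges in
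$H^s$, and $\tn{u_j}\le CR^{1/2}\tn{F}$. Define two forms supported in
$S$ by
\[
G=\sum_j\psi_ju_j,\qquad F'=-\sum_j\dbar\psi_j\wedge u_j .
\]
From \eqref{mult} and \eqref{cut} we get
\begin{equation}\label{gain}
\tn{G}\le CR^{1/2}\tn{F},\qquad \tn{F'}\le CR^{-1/2}\tn{F}.
\end{equation}

Each $B_{jk}v_{jk}$ is smooth on $\cn$. By the first inclusion in
\eqref{cone}, it satisfies $\dbar B_{jk}v_{jk}=B_{jk}A_{jk}F$ on $V_j$.
Hence
\[
\dbar(\psi_jB_{jk}v_{jk})
=\psi_jB_{jk}A_{jk}F+\dbar\psi_j\wedge B_{jk}v_{jk}
\qquad\text{on }R\Omega .
\]
Sum over all $j$ and over $k\le\ell$, and let $\ell\to\infty$. The
smooth forms being differentiated tend to $G$ in $H^s$. The right side
tends to $\sum_j\psi_jF-F'$ in $H^s$, by Lemma \ref{dyadic}. By the
definition of the closure,
\begin{equation}\label{approx}
G|_{R\Omega}\in\dom\dbar,\qquad \dbar G=F-F'\ \text{ on }R\Omega .
\end{equation}
In particular $F'\in Z$.

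\smallskip
\emph{Step 3: iteration.}
Fix $R$ so large that $CR^{-1/2}\le1/2$ in \eqref{gain}. Let
$f\in W^s_{(0,q)}(R\Omega)$ satisfy $\dbar f=0$ on $R\Omega$.
Multiplying an $H^s$ extension of $f$ by $\sum_j\psi_j$, we obtain an
extension $F_0\in Z$. Applied to $F_i$, Step 2 produces forms $G_i$ and
$F_{i+1}:=F_i'$. By \eqref{gain}, both $\tn{F_i}$ and $\tn{G_i}$ are
$O(2^{-i})$. All these forms are supported in $S$, so $F_i\to0$ and
$\sum_iG_i$ converges in $H^s$. By \eqref{approx},
\[
\dbar(G_0+\dots+G_{i-1})=f-F_i\qquad\text{on }R\Omega .
\]
Since $\dbar$ is a closed operator, the restriction of $\sum_iG_i$ to
$R\Omega$ lies in $\dom\dbar$ and is mapped to $f$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dyadic}]
The construction is a finite order version of the one in \cite{Ry}.
Take $\mu\in C_0^\infty(\Gamma\cap\ball(0,1/m))$ with
$\widehat\mu(0)=\int\mu=1$, and define $p$ by
\[
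\widehat p=1-(1-\widehat\mu)^m .
\]
Then $p$ is a linear combination of the first $m$ convolution powers of
$\mu$, so $p\in C_0^\infty(\Gamma\cap\ball(0,1))$. Let $P_k$ be
convolution with $2^{2nk}p(2^k\,\cdot)$ for $k\ge0$, let $P_{-1}=0$,
and set
\[
A_k=P_k-P_{k-1},\qquad B_k=P_k+P_{k-1}.
\]
The sum $\sum_{k\le\ell}B_kA_k$ telescopes to $P_\ell^2$. Its Fourier
multiplier $\widehat p(2^{-\ell}\xi)^2$ tends boundedly to $1$, so
$\sum_kB_kA_kF=F$ in $H^s$.

Write $\lambda=1+|\xi|$. Since $\widehat p(\xi)=1+O(|\xi|^m)$ and
$\widehat p$ decreases rapidly, the multipliers $a_k,b_k$ of $A_k,B_k$
satisfy
\[
|a_k|\le C\min\bigl(1,(\lambda/2^k)^m\bigr),\qquad
|b_k|\le C\min\bigl(1,(2^k/\lambda)^m\bigr).
\]
As $0<s<m$, summing geometric series over $2^k\le\lambda$ and over
$2^k>\lambda$ gives
\[
\sum_k4^{ks}|a_k|^2\le C\lambda^{2s},\qquad
\sum_k4^{-ks}|b_k|^2\le C\lambda^{-2s}.
\]
By the Cauchy--Schwarz inequality, the second bound implies
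\[
\lambda^{2s}\Bigl|\sum_kb_k\widehat v_k\Bigr|^2
\le C\sum_k4^{ks}|\widehat v_k|^2 .
\]
Plancherel's theorem now yields
\begin{align}
\sum_k4^{ks}\|A_kF\|_{L^2}^2&\le C\|F\|_{H^s}^2,\label{A}\\
\Bigl\|\sum_kB_kv_k\Bigr\|_{H^s}^2&\le C\sum_k4^{ks}\|v_k\|_{L^2}^2 .
\label{B}
\end{align}
Applied to finite blocks of terms, \eqref{B} also gives the convergence
in (b), since $w$ is bounded below on compact sets.

It remains to insert the weight. The cubes $Q_\nu=\nu+(-2,2)^{2n}$ have
bounded overlap, and on $Q_\nu$ the ratio $w/w(\nu)$ lies between two
positive constants that depend only on $n$. Since $A_k(\eta_\nu F)$ is
supported in $Q_\nu$,
\[
\|A_kF\|_w^2\le C\sum_\nu w(\nu)\|A_k(\eta_\nu F)\|_{L^2}^2 .
\]
Applying \eqref{A} to each $\eta_\nu F$ proves (a). Similarly
$\eta_\nu B_kv_k=\eta_\nu B_k(\mathbf{1}_{Q_\nu}v_k)$, so \eqref{B}
gives
\[
\|\eta_\nu u\|_{H^s}^2\le C\sum_k4^{ks}\|v_k\|_{L^2(Q_\nu)}^2 .
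\]
Multiplying by $w(\nu)$ and summing over $\nu$ proves (b).
\end{proof}

\noindent{\bf Final Remarks.}
Pseudoconvexity entered only through H\"ormander's estimate on the sets
$U_j$. Once the Sobolev spaces were defined, the regularity of the
boundary entered only through \eqref{cone}. This is why Lipschitz
domains and fractional $s$ need no separate argument. In particular,
Proposition \ref{exact} answers the question from \cite{Shaw} mentioned
in the Introduction. Forms of type $(p,q)$ are handled in the same way.

Kohn's theorem also gives Sobolev estimates for the weighted $L^2$
Neumann operator of a smoothly bounded domain. We do not recover those
estimates, and Theorem \ref{main} does not need them. Any $W^s$
solution of the $\dbar$ equation will do, because orthogonal projection
in $W^s$ then produces the canonical one.

\end{document}
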